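\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\ff}{\mathrm{I\!I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}

\begin{document}

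\title[Rigidity of domains in symmetric spaces]
{Curvature bounds and rigidity of domains\\ in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a strictly convex domain in an irreducible symmetric space $X^n$, $n\geq 3$, is determined by the first and second fundamental forms of its boundary, among all manifolds which obey either the upper or the lower sectional curvature bound of $X$. When $X$ is compact, a neighborhood of a single sphere of extremal curvature, or of a maximal flat, determines the whole space under the corresponding bound. These results prove a conjecture and answer a question of Connell-Islam-Nguyen-Spatzier, and extend rigidity theorems of Gromov and Schroeder-Ziller. The proofs combine a local form of Ghomi's comparison of planar sections with an elliptic system for Jacobi fields and a continuation argument of Hartogs type.
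\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a simply connected symmetric space of compact or noncompact type and dimension $n\geq 3$, and $k$ is the maximum or the minimum of its sectional curvature $K_X$. A Riemannian $n$-manifold $M$ \emph{obeys the bound $k$} if $K_M\leq k=\max K_X$, or $K_M\geq k=\min K_X$. Manifolds and metrics are smooth, and the second fundamental form $\ff$ of a boundary is signed so as to be positive for Euclidean balls. A \emph{strictly convex domain} $\Omega\subset X$ is a compact connected $n$-dimensional submanifold whose boundary is nonempty and has $\ff>0$.

Gromov \cite[Sec. 5]{BGS}, Schroeder-Strake \cite{SS}, and Schroeder-Ziller \cite{SZ} found that in many cases the metric of $X$ cannot be changed on a compact convex set without violating its curvature bounds. Their arguments use the bound which is nearer to zero, and rely on totally geodesic submanifolds of that curvature meeting along geodesics. For the other bound this fails already in the complex projective and hyperbolic planes, where complex lines meet only in points. We treat both bounds in every rank, and require the metrics to match only to first order along a hypersurface.

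\begin{theorem}\label{thm:main}
Suppose that $X$ is irreducible or $k=0$. Let $\Omega\subset X$ be a strictly convex domain, and $M$ be a complete connected manifold with boundary which obeys the bound $k$. Then every isometry $\partial\Omega\to\partial M$ which preserves $\ff$ extends to an isometry $\Omega\to M$.
\end{theorem}

Results of this form for model spaces of constant curvature, which are related to the gap theorems of Greene-Wu \cite{GW}, are due to Ghomi \cite{Gh} under upper curvature bounds, and to Hang-Wang \cite{HW} under lower ones. For compact $X$ of rank two and $k=0$, Theorem \ref{thm:main} puts no condition on the size of $\Omega$, unlike the corresponding result of \cite{SZ}. For higher rank and $k\neq0$ we know of no earlier result. When $X$ is compact, far less than the complement of a convex set is needed:

\begin{theorem}\label{thm:main2}
Suppose that $X$ is compact and irreducible. Let $A\subset X$ be a closed connected totally geodesic surface of curvature $k$ if $k>0$, and a maximal flat torus if $k=0$. Let $M$ be a complete connected manifold without boundary which obeys the bound $k$. Then every local isometry from a connected open neighborhood of $A$ into $M$ extends to a Riemannian covering $X\to M$.
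\end{theorem}

For instance, a complete connected $2m$-manifold with $K\leq 4$ which contains a copy of some neighborhood of a line in $\mathbf{CP}^m$, $m\geq2$, is covered by $\mathbf{CP}^m$. For round spheres Theorem \ref{thm:main2} is known in stronger forms, due to Panov-Petrunin \cite[Thm. 1.4]{PP} and, for the upper bound, Mazet \cite{Ma}; see also Andersson-Howard \cite{AH}. Irreducibility cannot be dropped from either theorem, and the neighborhood of $A$ cannot be replaced by an arbitrary open set (Notes \ref{note:reducible} and \ref{note:ball}). In rank one we obtain:

\begin{corollary}\label{cor:main}
Suppose that $(X,g_0)$ has rank one, and let $g$ be a metric on $X$ which agrees with $g_0$ outside a compact set $Z\neq X$. Then $g$ is isometric to $g_0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $X$ is noncompact and $K_g\geq \min K_X$;
\item[(ii)] $X$ is compact, $K_g\leq\max K_X$, and $Z$ contains all minimizing $g_0$-geodesics between its points.
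\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take a ball $\Omega$ with $Z\subset\inte(\Omega)$, and apply Theorem \ref{thm:main} to $M=(\Omega,g)$. The resulting isometry is the identity near $\partial\Omega$, and so extends to $X$.

For (ii), we may assume that $Z$ has an interior point $o$, since otherwise $g=g_0$. By Theorem \ref{thm:main2} it is enough to find a totally geodesic $2$-sphere of maximal curvature which misses $Z$. If $X$ is a round sphere, then $Z$ has no antipodal points, so it lies in an open hemisphere and we are done. Otherwise the cut locus of $o$ is a projective hyperplane, which contains such a $2$-sphere. If $Z$ met this hyperplane, it would contain a closed geodesic through $o$. That is impossible in positive curvature, by concavity of the distance from $\partial Z$ \cite[Thm. 1.10]{CG}.
\end{proof}

Connell-Islam-Nguyen-Spatzier \cite{CINS} proved (ii) under the additional assumption $K_g\geq0$. They showed that this assumption is needed for surfaces, and asked whether it can be removed in higher dimensions. They also conjectured (i) \cite[Conj. 1]{CINS}, in the setting $\min K_X\leq K_g\leq 0$, and noted that it holds when $X$ is a real hyperbolic space or $Z$ has small diameter. Corollary \ref{cor:main} settles both problems, and shows that the bound $K_g\leq0$ is not needed in the conjecture.

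Our starting point is the idea behind \cite[Prop. 4.4]{Gh}. There a convex hypersurface of the model space is cut by a totally geodesic surface, and the resulting curve is carried to $M$, where it has the same curvature. The theorems of Schur and Reshetnyak then show that its chords keep their lengths, and Kirszbraun's theorem fills in the interior. In Section \ref{sec:planes} we find enough totally geodesic surfaces in $X$ to make such cuts. In Section \ref{sec:schur} we prove the equality of chords for small cuts, under a curvature bound from either side. This yields a family of totally geodesic disks in $M$. Kirszbraun's theorem is not available here, and the main step, in Section \ref{sec:extension}, is to show that the disks nevertheless fit together: their failure to do so solves an elliptic system with zero boundary values. Hence local isometries extend across hypersurfaces which are convex along just one suitable plane. This generalizes the two-convexity found in constant curvature by Panov-Petrunin \cite{PP}, after Buyalo. Both theorems are deduced from it in Section \ref{sec:proof}.

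\section{Extremal Planes}\label{sec:planes}

Here we study the tangent planes of $X$ with curvature $k$. From now on we assume that $X$ is irreducible or $k=0$. We first recall some standard facts \cite{He}.

Let $G$ be the identity component of the isometry group of $X$, and identify its Lie algebra $\fg$ with the space of Killing fields. The stabilizer $G_x$ of $x\in X$ is connected, and $\fg=\fk_x\oplus\fp_x$. Here $\fk_x=[\fp_x,\fp_x]$ consists of the fields which vanish at $x$, and $\fp_x$ of those whose covariant derivative vanishes at $x$. For $v\in T_xX$, let $\tau_v\in\fp_x$ be the field with $\tau_v(x)=v$. It generates the transvections along the geodesic tangent to $v$. The isotropy action of $\xi\in\fk_x$ is written $\xi v:=\nabla_v\xi$.

Vectors $v$, $w\in T_xX$ \emph{commute} if $[\tau_v,\tau_w]=0$. This is equivalent to $R(w,v)v=0$, and also to $w\perp\fk_xv$. Commuting vectors lie in a maximal abelian subspace $\fa\subset T_xX$. The roots $\alpha\in\fa^*\cong\fa$ give orthogonal decompositions
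$$
T_xX=\fa\oplus\bigoplus\fp_\alpha,\qquad \fk_x=\fm\oplus\bigoplus\fk_\alpha,
$$
indexed by the pairs $\pm\alpha$. There are isomorphisms $\fk_\alpha\to\fp_\alpha$, $\xi\mapsto\xi^\sharp$, such that
\begin{equation}\label{eq:roots}
R(w,v)v=\pm\alpha(v)^2w,\qquad \xi v=\alpha(v)\xi^\sharp,\qquad \fm v=0,
\end{equation}
for $v\in\fa$, $w\in\fp_\alpha$, and $\xi\in\fk_\alpha$, where the sign is that of $K_X$. The roots span $\fa$, and form an irreducible, possibly nonreduced, root system when $X$ is irreducible. A vector of $\fa$ is \emph{regular} if no root vanishes on it.

We call a plane $\sigma\subset T_xX$ \emph{extremal} if $K_X(\sigma)=k$ and, in case $k=0$, it also contains a regular vector. The following observation is a variant of \cite[Lem. 2.2]{Gh}.

\begin{lemma}\label{lem:R}
If $M$ obeys the bound $k$ and $K_M(\sigma)=k$, then $R(w,v)v=kw$ for all orthonormal $v$, $w\in\sigma$. In particular $R(\sigma,\sigma)\sigma\subset\sigma$.
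\end{lemma}

\begin{proof}
The quadratic form of the self-adjoint operator $R(\cdot,v)v$ attains an extreme value on the unit sphere of $v^\perp$ at $w$. So $w$ is an eigenvector.
\end{proof}

Thus every extremal plane of $X$ is tangent to a complete totally geodesic surface of curvature $k$. If $|k|=\max|K_X|$, then all roots have length at most $\sqrt{|k|}$, by \eqref{eq:roots}. In that case, if $v$, $w$ is an orthonormal basis of an extremal plane and $v\in\fa$, Lemma \ref{lem:R} shows that
\begin{equation}\label{eq:long}
\alpha_0:=\sqrt{|k|}\,v\ \text{ is a root},\qquad\text{and}\qquad w\in\fp_{\alpha_0}.
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $\sigma\subset T_xX$ be an extremal plane.
\begin{enumerate}
\item[(i)] If $k=0$, then $\fk_x$ is spanned by elements each of which annihilates a nonzero vector of $\sigma$.
\item[(ii)] If $k\neq0$, and $z\perp\sigma$ commutes with some $v\in\sigma\setminus\{0\}$, then $z$ commutes with all of $\sigma$. So $\fk_xv+\sigma$ is the same for all $v\in\sigma\setminus\{0\}$.
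\item[(iii)] No proper $G_x$-invariant subspace of $T_xX$ contains $\fk_x\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $\fa\supset\sigma$. Then $\fm$ annihilates $\sigma$, and $\fk_\alpha$ annihilates $\sigma\cap\ker\alpha\neq0$.

(ii) In rank one $z=0$. In higher rank $|k|=\max|K_X|$. Let $|v|=1$, choose $\fa$ containing $v$ and $z$, and apply \eqref{eq:long}. Since $\alpha_0(z)=0$, $z$ commutes with $w$. The last claim follows by taking orthogonal complements.

(iii) This is clear when $X$ is irreducible. Otherwise $k=0$, and $\sigma$ contains a regular vector $v\in\fa$, so $\fk_xv=\fa^\perp$. An invariant subspace orthogonal to $\fk_x\sigma$ therefore lies in $\fa$. By \eqref{eq:roots} all roots vanish on it, so it is zero.
\end{proof}

\begin{lemma}\label{lem:hyperplane}
Every hyperplane $z^\perp\subset T_xX$ contains an extremal plane.
\end{lemma}

\begin{proof}
First let $k=0$. By Kostant's convexity theorem \cite{Ko}, the orthogonal projection of the orbit $G_xz$ to $\fa$ is the convex hull of an orbit of the Weyl group. The barycenter of that orbit is $0$. So $z^\perp$ contains a maximal abelian subspace, and hence an extremal plane.

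Next let $k\neq0$. If $X$ has constant curvature, or $|k|<\max|K_X|$, then $X$ has rank one, and the $k$-eigenspace of $R(\cdot,v)v$ has dimension at least $2$ for every unit vector $v$. So we may take any unit vector $v\perp z$, and an eigenvector $w\perp z$.

In the remaining case, choose an extremal plane $\sigma$ on which the projection of $z$ is shortest. Suppose that this projection is $av$, where $a>0$ and $v$, $w$ is an orthonormal basis of $\sigma$. For each $\xi\in\fk_x$,
$$
f(t):=\langle z,e^{t\xi}v\rangle^2+\langle z,e^{t\xi}w\rangle^2
$$
has a minimum at $0$. Since $f'(0)=2a\langle z,\xi v\rangle$, $z$ commutes with $v$. Choose $\fa$ containing $v$ and $z$, and let $\alpha_0$ be as in \eqref{eq:long}. For $\xi\in\fk_\alpha$ with $\alpha\neq\pm\alpha_0$, we have $\langle z,\xi w\rangle=-\langle\xi z,w\rangle=0$. So
$$
0\leq f''(0)=2a\langle z,\xi^2v\rangle=-2a\,\alpha(z)\alpha(v)|\xi^\sharp|^2.
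$$
The root system is irreducible and differs from $\{\pm\alpha_0\}$. Thus there is a root $\alpha\neq\alpha_0$ with $\alpha(v)>0$. Then $\alpha_0-\alpha$ is a root too, and it is positive on $v$ because $|\alpha|\leq|\alpha_0|$. Hence $\alpha(z)\leq0$ and $(\alpha_0-\alpha)(z)\leq0$. This contradicts $\alpha_0(z)=a\sqrt{|k|}>0$.
\end{proof}

\section{Comparison of Small Slices}\label{sec:schur}

Here we prove a local substitute for the theorems of Schur and Reshetnyak, as they are used in \cite{Gh}. We work under the following assumption:

\begin{enumerate}
\item[$(*)$] $\Omega\subset X$ is an $n$-dimensional submanifold with boundary $\Gamma$, and $M$ is a manifold with boundary which obeys the bound $k$. Near a point $p\in\Gamma$ there is an isometry $\phi\colon\Gamma\to\partial M$ which preserves $\ff$, and $\ff$ is positive definite on an extremal plane $\sigma\subset T_p\Gamma$.
\end{enumerate}

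Extend $d\phi$ to a bundle isometry $\Phi\colon TX|_\Gamma\to TM|_{\partial M}$ by matching the inward normals. By the formulas of Gauss and Weingarten, $\Phi$ commutes with covariant differentiation along $\Gamma$. Enlarge $M$ near $\phi(p)$ to a manifold $M^+$ without boundary, on which no curvature bound is assumed. Let $\rho$ and $\tilde\rho$ be the signed distances from $\Gamma$ and $\partial M$, which are positive inside $\Omega$ and $M$.

Let $S$ be a small disk centered at $p$ in the totally geodesic surface tangent to $\sigma$. Since $\Hess\rho=-\ff$ on $T_p\Gamma$, the function $\rho|_S$ has negative definite Hessian and attains its maximum $0$ at $p$. So for $g\in G$ near the identity $e$ with $\rho(gp)>0$, the set
$$
D=D_g:=gS\cap\Omega
$$
is a compact convex disk in $gS$ with smooth boundary in $\Gamma$. It shrinks to $p$ as $g\to e$. We call $D$ a \emph{slice}, and a statement about \emph{small} slices is one which holds for all $g$ close enough to $e$. Constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, do not depend on the slice.

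\begin{lemma}\label{lem:slice}
Let $a$, $b$ be distinct boundary points of a small slice $D$. Then the angles $\theta$, $\psi$ which the chord $ab$ makes with $\partial D$ satisfy $\sin\theta\asymp\sin\psi$. Furthermore, the short geodesic of $M^+$ from $\phi(a)$ to $\phi(b)$ lies in $M$.
\end{lemma}

\begin{proof}
The eigenvalues of $-\Hess(\rho|_D)$ lie in $[1/C,C]$. Integrating from the maximum point of $\rho|_D$ gives $|\nabla(\rho|_D)|\asymp\sqrt\mu$ on $\partial D$, where $\mu:=\max_D\rho$. Likewise, the derivative of $\rho$ along the chord has size $\asymp|ab|$ at both ends. So both sines are $\asymp|ab|/\sqrt\mu$.

The unit tangents of the geodesic from $\phi(a)$ to $\phi(b)$ are close to $\Phi(\sigma)$, where $\Hess\tilde\rho$ is negative definite. Thus $\tilde\rho$ is concave along this geodesic. It vanishes at the ends, so it is nonnegative.
\end{proof}

Let $\sn$ be the solution of $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and set $\cs:=\sn'$. Fix $o\in\partial D$. Let $r$ be the distance from $o$ in $gS$, and $\tilde r$ be the distance from $\phi(o)$ in $M^+$. Set
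$$
f:=\int_0^r\sn,\qquad \tilde f:=\int_0^{\tilde r}\sn,\qquad E:=\Hess\tilde f+(k\tilde f-1)I.
$$
We regard $E$ both as a bilinear form and as an operator. The corresponding tensor of $f$ vanishes on $gS$. Note that $E\,\nabla\tilde f=0$ and $|E|\leq C\tilde r^2$. By Lemma \ref{lem:slice} and the Hessian comparison theorem, $E$ is semidefinite along $\phi(\partial D)$, with a fixed sign.

\begin{lemma}\label{lem:chords}
If $D$ is small, then $E$ annihilates the tangent vectors of $\phi(\partial D)$. Furthermore, $\tilde f\circ\phi=f$ and $\nabla\tilde f\circ\phi=\Phi\nabla f$ on $\partial D$.
\end{lemma}

\begin{proof}
Let $c\colon[0,\ell]\to\partial D$ be a unit speed parametrization with $c(0)=c(\ell)=o$. Along $\phi\circ c$ set
$$
T:=\Phi c',\qquad W:=\nabla\tilde f-\Phi\nabla f,\qquad w:=\tilde f-f,
$$
where $f$ is evaluated along $c$. Then $W$ and $w$ vanish at $0$ and $\ell$. Since $\Phi$ is parallel and $D$ is totally geodesic,
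\begin{equation}\label{eq:W}
W'=ET-kwT,\qquad w'=\langle W,T\rangle.
\end{equation}
Put $q:=|E(T,T)|^{1/2}$. As $E$ is semidefinite and $\tilde r\leq Cr$, we have $|ET|\leq|E|^{1/2}q\leq Crq$. So Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
|W|+|w|\leq C\ell\int_0^\ell q.
\end{equation}

Let $(r,\theta)$ be polar coordinates at $o$, with $\theta$ measured from $c'(0)$ so that $0\leq\theta\leq\pi$ on $D$, and let $e_\theta:=\partial_\theta/\sn(r)$. The function $h:=-\sn(r)\cos\theta$ is smooth and satisfies $\Hess h=-khI$. So $Y:=\Phi\nabla h$ satisfies $Y'=-khT$ and $h'=\langle Y,T\rangle$. With \eqref{eq:W} this gives $(\langle W,Y\rangle+kwh)'=E(T,Y)$. Hence
\begin{equation}\label{eq:integral}
\int_0^\ell E(T,Y)=0.
\end{equation}

On $(0,\ell)$ we have
$$
c'=\cos\psi\,\partial_r+\sin\psi\,e_\theta,\qquad \nabla h=-\cs(r)\cos\theta\,\partial_r+\sin\theta\,e_\theta,
$$
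where $\theta$, $\psi\in(0,\pi)$ are angles between $\partial D$ and the chord from $o$. Thus $Y=aT+b\,\Phi\partial_r$, where $a=\sin\theta/\sin\psi\asymp1$ and $|b|\leq C$ by Lemma \ref{lem:slice}. Since $\sn(r)\Phi\partial_r=\nabla\tilde f-W$ and $E\,\nabla\tilde f=0$,
$$
|E(T,\Phi\partial_r)|\leq\frac{|ET|\,|W|}{\sn(r)}\leq Cq|W|.
$$
Because $E(T,T)$ has a fixed sign, \eqref{eq:gronwall} and \eqref{eq:integral} now yield
$$
\int_0^\ell q^2\leq C\int_0^\ell q|W|\leq C\ell\Big(\int_0^\ell q\Big)^2\leq C\ell^2\int_0^\ell q^2.
$$
For small slices $C\ell^2<1$, so $q\equiv0$. Then $ET$, $W$, and $w$ vanish as well.
\end{proof}

\begin{proposition}\label{prop:disk}
Every small slice $D$ admits a unique totally geodesic isometric immersion $F_D\colon D\to M$ with $F_D=\phi$ and $dF_D=\Phi$ along $\partial D$. For any $o\in\partial D$,
\begin{equation}\label{eq:FD}
F_D=\exp_{\phi(o)}\circ\,\Phi\circ\exp_o^{-1}.
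\end{equation}
\end{proposition}

\begin{proof}
Any such map satisfies \eqref{eq:FD}, so we take this formula as the definition. Apply Lemma \ref{lem:chords} with each end of a chord $ab$ as the base point. It shows that the geodesic from $\phi(a)$ to $\phi(b)$ has length $|ab|$, and that its velocities at both ends are the images under $\Phi$ of those of $ab$. So $F_D=\phi$ on $\partial D$, and $F_D(D)\subset M$ by Lemma \ref{lem:slice}. Also $dF_D=\Phi$ along $\partial D$, since this holds on $c'$ and $\partial_r$.

Let $\gamma\colon[0,r_0]\to M$ be the image of a chord from $o$. Then $J:=dF_D(\partial_\theta)$ is a normal Jacobi field along $\gamma$ with $J(0)=0$ and $|J'(0)|=1$. Let $J_1$ be the product of $\sn$ with a parallel field, chosen so that $J_1(r_0)=J(r_0)$. Let $Q$ be the index form of $\gamma$, and $Q_k(V):=\int_0^{r_0}(|V'|^2-k|V|^2)$. As $\gamma$ is short, $J$ and $J_1$ are the unique minimizers of $Q$ and $Q_k$ respectively, among normal fields with the same end values. Since $J(r_0)$ is a combination of $T$ and $\gamma'$, it is annihilated by $E$. Therefore
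$$
Q(J)=\Hess\tilde r\big(J(r_0),J(r_0)\big)=\frac{\cs(r_0)}{\sn(r_0)}|J(r_0)|^2=Q_k(J_1).
$$
If $K_M\leq k$, then $Q(J)\geq Q_k(J)\geq Q_k(J_1)$. If $K_M\geq k$, then $Q(J)\leq Q(J_1)\leq Q_k(J_1)$. In both cases equality holds throughout, so $J=J_1$ and $K_M(\gamma',J)=k$. Hence $P:=J/\sn(r)$ is a unit field which is parallel along the rays from $o$, and $F_D$ is isometric.

The second fundamental form of $F_D$ annihilates $\partial_r$, because $\gamma'$ and $P$ are parallel along the rays. By Lemma \ref{lem:R}, $\nabla_r\nabla_\theta P=R(\gamma',J)P$ is tangent to $F_D$. So the normal component of $\nabla_\theta P$ is parallel along each ray. It vanishes at $r=0$, where $P$ moves in the fixed plane $\Phi(T_oD)$. Thus $F_D$ is totally geodesic.
\end{proof}

\section{Extension of Local Isometries}\label{sec:extension}

Here we assemble the maps $F_D$ into a single isometry. We will often use that a local isometry $F$ satisfies
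\begin{equation}\label{eq:exp}
F=\exp_{F(x)}\circ\, dF_x\circ\exp_x^{-1}
\end{equation}
at all points which are joined to $x$ by a short geodesic within its domain.

\begin{proposition}\label{prop:local}
Under assumption $(*)$, $\phi$ extends to an isometry between neighborhoods of $p$ in $\Omega$ and of $\phi(p)$ in $M$.
\end{proposition}

We begin by differentiating $F_D$ with respect to the slice. Fix a small slice $D=D_g$, of diameter $d$. For $\xi\in\fg$ set $g_t:=\exp(t\xi)$, $D_t:=D_{g_tg}$, and
$$
V_\xi(x):=\frac{d}{dt}\Big|_{t=0}F_{D_t}(g_tx),\qquad x\in\inte(D).
$$
The point $o$ in \eqref{eq:FD} may locally be chosen to depend smoothly on $g$. So $V_\xi$ is linear in $\xi$, and extends to a smooth section of $F_D^*TM$ over the closed disk $D$.

Let $\gamma$ be a unit speed chord of $D$. It meets $\Gamma$ transversely. The curve $F_{D_t}\circ g_t\gamma$ is a geodesic, and its position and velocity on $\partial M$ correspond under $\phi$ and $\Phi$ to those of $g_t\gamma$ on $\Gamma$. Differentiating in $t$, and using that $\Phi$ is parallel, we find that $V_\xi$ is a Jacobi field along $F_D\circ\gamma$, with
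\begin{equation}\label{eq:cauchy}
V_\xi=\Phi\,\xi,\qquad \nabla_{\gamma'}V_\xi=\Phi\,\nabla_{\gamma'}\xi\qquad\text{at the ends of $\gamma$}.
\end{equation}
Killing fields are Jacobi fields along $\gamma$, and Wronskians of Jacobi fields are constant. Hence, for all $\xi$, $\eta\in\fg$ and $v\in TD$,
\begin{equation}\label{eq:wronskian}
\langle\nabla_vV_\xi,V_\eta\rangle-\langle V_\xi,\nabla_vV_\eta\rangle
=\langle\nabla_v\xi,\eta\rangle-\langle\xi,\nabla_v\eta\rangle.
\end{equation}

At each $x\in D$ we split $V$ into the linear maps
$$
u_x(\xi):=V_\xi(x),\quad\xi\in\fk_x,\qquad\text{and}\qquad L_xw:=V_{\tau_w}(x),\quad w\in T_xX.
$$
Thus $u_x$ measures how the image of $x$ moves when the slice is rotated about $x$. Fix a norm on $\fg$. By \eqref{eq:cauchy} and the Jacobi equation, $|V_\xi|+|\nabla V_\xi|\leq C|\xi|$, and $|V_\xi(x)|=|\xi(x)|+O(d|\xi|)$. So for small slices $L$ is invertible, with $|L|$, $|L^{-1}|\leq2$.

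\begin{lemma}\label{lem:system}
Let $\zeta\colon D\to\fg$ be a smooth map with $\zeta_x\in\fk_x$ for all $x$. Then, for unit vectors $v\in T_xD$,
\begin{equation}\label{eq:system}
\nabla_v\big(u(\zeta)\big)=\big((L_x^*)^{-1}-L_x\big)(\zeta_xv)+O\big((|\zeta_x|+|\partial_v\zeta|)\,|u_x|\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi:=\zeta_x$. The left side equals $\nabla_vV_\xi+V_{\partial_v\zeta}(x)$. Setting $\eta=\tau_w$ in \eqref{eq:wronskian} gives
$$
\langle\nabla_vV_\xi,L_xw\rangle=\langle\xi v,w\rangle+\langle u_x(\xi),\nabla_vV_{\tau_w}\rangle
$$
for all $w\in T_xX$. So $\nabla_vV_\xi=(L_x^*)^{-1}(\xi v)+O(|\xi||u_x|)$. Next, differentiating $\zeta_y(y)=0$ shows that the Killing field $\partial_v\zeta$ has value $-\xi v$ at $x$. Thus $\partial_v\zeta+\tau_{\xi v}\in\fk_x$, and $V_{\partial_v\zeta}(x)=-L_x(\xi v)+u_x(\partial_v\zeta+\tau_{\xi v})$.
\end{proof}

The next lemma is the key step. For $k=0$ its proof is an infinitesimal form of the use of intersecting flats in \cite{BGS,SZ}. For $k\neq0$ we eliminate $L$ from \eqref{eq:system}.

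\begin{lemma}\label{lem:u}
If $D$ is small, then $u\equiv0$.
\end{lemma}

\begin{proof}
By \eqref{eq:cauchy}, $u=0$ on $\partial D$. Suppose first that $k=0$, and let $x\in\inte(D)$. If $\xi\in\fk_x$ annihilates a nonzero $v\in T_xD$, then $\xi$ vanishes along the chord tangent to $v$. By \eqref{eq:cauchy}, so does $V_\xi$. Such fields span $\fk_x$ by Lemma \ref{lem:algebra}(i), and thus $u_x=0$.

Suppose now that $k\neq0$. Fix $x_0\in\inte(D)$ and an orthonormal basis $e_1$, $e_2$ of $T_{x_0}D$, and use the corresponding normal coordinates on $D$. Transvections along the geodesics from $x_0$ identify each $\fk_x$ with $\fk:=\fk_{x_0}$. They also extend $e_i$ to a frame $e_i=\partial_i+O(d)$ on $D$. Parallel transport along the same geodesics trivializes $F_D^*TM$, with bounded connection form. In this way $u$ becomes a map $D\to\operatorname{Hom}(\fk,\R^n)$.

Since $k\neq0$, a multiple $j\in\fk$ of $[\tau_{e_1},\tau_{e_2}]$ satisfies $je_1=e_2$ and $je_2=-e_1$. The flow of the corresponding element of $\fk_x$ fixes $x$ and preserves the totally geodesic surface containing $D$. For this flow $D_t=D$. Therefore $u(j)\equiv0$.

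Let $N:=\{(\xi_1,\xi_2)\in\fk\times\fk:\xi_1e_1+\xi_2e_2=0\}$. Define an operator $\mathcal D$ with constant coefficients by
$$
(\mathcal Du)(\xi_1,\xi_2):=\partial_1u(\xi_1)+\partial_2u(\xi_2),\qquad(\xi_1,\xi_2)\in N.
$$
Apply \eqref{eq:system} to $(\xi_1,e_1)$ and $(\xi_2,e_2)$, and add. The terms involving $L$ cancel, and we obtain
\begin{equation}\label{eq:Du}
|\mathcal Du|\leq C|u|+Cd\,|\nabla u|.
\end{equation}

We claim that the symbol of $\mathcal D$ at any unit covector $(a_1,a_2)$ is injective on the maps which annihilate $j$. Let $v:=a_1e_1+a_2e_2$, $v':=jv$, and $\xi\in\fk$. By Lemma \ref{lem:algebra}(ii), $\xi v=\eta v'+sv+tv'$ for some $\eta\in\fk$ and $s$, $t\in\R$. Then $\xi':=\xi-tj$ and $\eta':=\eta-sj$ satisfy $\xi'v=\eta'v'$. This means that
$$
(\xi_1,\xi_2):=(a_1\xi'+a_2\eta',\ a_2\xi'-a_1\eta')\in N.
$$
Since $a_1\xi_1+a_2\xi_2=\xi'$, a map in the kernel of the symbol annihilates $\xi'$. If it annihilates $j$, it therefore annihilates $\xi$, which proves the claim.

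Extend $u$ by zero to $\R^2$. By the claim and Plancherel's theorem, $\|\nabla u\|\leq C\|\mathcal Du\|$ in the $L^2$ norm. Here $C$ does not depend on the slice, because $T_{x_0}D$ is congruent to $\sigma$ under $G$. Now \eqref{eq:Du} and the Poincar\'e inequality $\|u\|\leq Cd\|\nabla u\|$ give $\|\nabla u\|\leq Cd\|\nabla u\|$. So $u\equiv0$ when $d$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Choose a small open neighborhood $\mathcal O$ of $e$ in $G$ on which the submersion $g\mapsto gp$ has connected fibers. For $g\in\mathcal O$ with $x=gp\in\inte(\Omega)$, set
$$
F(x):=F_{D_g}(x).
$$
The derivative of the right side along the fiber over $x$ is $u_x$, which vanishes by Lemma \ref{lem:u}. So $F$ is a well-defined smooth map into $M$, and $dF_x=L_x$.

By \eqref{eq:system}, $dF_x^*\,dF_x$ is the identity on $\fk_x(g\sigma)$ for every $g$ in the fiber over $x$. This fiber is open in a coset of the connected group $G_x$. By analyticity, $dF_x^*\,dF_x$ is then the identity on all $G_x$-translates of $\fk_x(g\sigma)$. These span $T_xX$ by Lemma \ref{lem:algebra}(iii). Hence $F$ is a local isometry.

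By the uniform concavity of $\rho$ on slices, any chord of $D_g$ through $x$ has an end $b$ with $|xb|\leq C\sqrt{\rho(x)}$. The distance from $F(x)$ to $\phi(b)$ is at most $|xb|$. So $F$ extends continuously to $\Gamma$ by $\phi$. Applying \eqref{eq:exp} at a point of the inward normal at $p$ shows that $F$ is smooth up to $\Gamma$ near $p$. Thus it restricts to the desired isometry.
\end{proof}

\begin{corollary}\label{cor:hartogs}
Let $M$ be a complete manifold without boundary which obeys the bound $k$. Let $f$ be a smooth function near $p\in X$, with $f(p)=0$ and $df_p\neq0$. Suppose that $\Hess f$ is negative definite on an extremal plane in $\ker df_p$. Then every local isometry $F\colon\{f<0\}\to M$ coincides near $p$ with a local isometry defined on a full neighborhood of $p$.
\end{corollary}

\begin{proof}
Take $x\in\{f<0\}$ close to $p$ on the normal geodesic of $\Gamma:=\{f=0\}$. Then \eqref{eq:exp} extends $F$ to a smooth map $\tilde F$ near $p$. By continuity, the pullback metric of $\tilde F$ agrees with that of $X$ to infinite order along $\Gamma$. So $\tilde F$ is a diffeomorphism near $p$, and $(*)$ holds for $\Omega=\{f\geq0\}$, its image under $\tilde F$, and $\phi=\tilde F|_\Gamma$. The isometry given by Proposition \ref{prop:local} joins $F$ smoothly, since both send the normal geodesics of $\Gamma$ to those of $\phi(\Gamma)$.
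\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:proof}

For the first theorem we move inward through convex level sets, as is done for the boundary rigidity problem by Stefanov-Uhlmann-Vasy \cite{SUV}. A smooth function is \emph{strictly convex} if its Hessian is positive definite.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:hyperplane}, $(*)$ holds at every point of $\partial\Omega$. The isometries of Proposition \ref{prop:local} are determined by their action on normal geodesics. So they combine into an isometry between collars of $\partial\Omega$ and $\partial M$. Thus gluing $Z:=X\setminus\inte(\Omega)$ to $M$ produces a smooth complete connected manifold $M'$ which obeys the bound $k$, and the inclusion $Z\to M'$ extends to a local isometry $F$ on a neighborhood of $Z$.

There is a strictly convex function $f_0$ on $\Omega$. If $K_X\leq0$, take the squared distance from a point. If $K_X\geq0$, use that every compact manifold with nonnegative curvature and strictly convex boundary carries such a function \cite{Es}, \cite[Lem. 2.1]{PSUZ}. The function $e^{-\rho}$ is strictly convex on a collar $\{0\leq\rho\leq\epsilon\}$. Rescale and translate $f_0$ so that its values lie in $(e^{-\epsilon},1)$. Let $f$ be a regularized maximum of $f_0$ and $e^{-\rho}$ on the collar, and $f:=f_0$ elsewhere. Then $f$ is strictly convex, and attains its maximum $1$ exactly on $\partial\Omega$, where $df\neq0$. Its critical points are nondegenerate minima. Since $\Omega$ is connected, there is only one, say $o$.

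Suppose that $F$ has been extended to $Z\cup\{f>t\}$, where $t>f(o)$. Corollary \ref{cor:hartogs} applies to $t-f$ at each point of $\{f=t\}$, by Lemma \ref{lem:hyperplane}. The local extensions agree along normal geodesics. So $F$ extends to $Z\cup\{f>t'\}$ for some $t'<t$. It follows that $F$ extends to $X\setminus\{o\}$. For $x$ near $o$, \eqref{eq:exp} holds on a dense subset of a neighborhood of $o$, and so $F$ extends across $o$ as well. As $X$ is complete, $F\colon X\to M'$ is a Riemannian covering.

Suppose that $\gamma$ is a nontrivial deck transformation. Since $F$ is injective on $Z$, we have $\gamma Z\subset\Omega$. So $\gamma Z$ is compact, and $f$ has a maximum on it. But each point of $Z$ is interior to a geodesic segment contained in $Z$, because $\partial\Omega$ is strictly convex. This contradicts strict convexity of $f$. Hence $F$ is an isometry, and it maps $\Omega$ onto $M$.
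\end{proof}

In Theorem \ref{thm:main2} no convex function is available. Instead we move $A$ by isometries of $X$, in the manner of the continuity principle of several complex variables. Assume the hypotheses of that theorem, and let $F$ be the given local isometry. Equip $G$ with the bi-invariant metric, proportional to the Killing form, for which $|\tau_v|=|v|$. Then $\fk_x\perp\fp_x$ for all $x$.

Let $\X$ be the space of germs of local isometries from $X$ to $M$. It is Hausdorff, since local isometries are determined by their $1$-jets. The projection $\pi\colon\X\to X$ is a local homeomorphism, and we give $\X$ the pullback metric. A \emph{lift} of $g\in G$ is a continuous map $s\colon A\to\X$ with $\pi\circ s=g|_A$. As $A$ is compact, $\pi$ is injective near $s(A)$, so all elements near $g$ have lifts near $s$. Thus the pairs $(g,s)$ form a Hausdorff space locally homeomorphic to $G$. Let $\G$ be the component containing the lift of $e$ given by $F$, again with the pullback metric. We identify its tangent spaces with $\fg$ by left translation.

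We will show that $\G$ is complete. Suppose that it is not, and let $\delta(z)$ be the distance from $z\in\G$ to the complement of $\G$ in its metric completion. Then $\delta$ is finite and $1$-Lipschitz, and $\delta(z)$ is the radius of the largest open ball on which $\exp_z$ is defined. Call a unit vector $\lambda\in\fg$ \emph{blocked} at $z$ if $\exp_z(\delta(z)\lambda)$ is undefined. Since the domain of the exponential map is open, each $z$ has a blocked vector, and the set of such pairs $(z,\lambda)$ is closed.

\begin{lemma}\label{lem:blocked}
If $\lambda$ is blocked at some point of $\G$, then there are $p\in A$ and $v\in(T_pA)^\perp$ such that $\lambda=\tau_v$, and every extremal plane in $T_pA$ contains a nonzero vector which commutes with $v$.
\end{lemma}

\begin{proof}
Let $\lambda$ be blocked at $z=(g,s)$. The group $G$ acts on germs, and hence on lifts, covering left translation. So, replacing $\G$ by a translate, we may assume that $g\exp(\delta(z)\lambda)=e$. For small $\epsilon>0$, let $b$ be the distance in $G$ from $\exp(-\epsilon\lambda)$, minus $\epsilon$. Then $B:=\{b<0\}$ is a convex ball, $b(e)=0$, and $\nabla b(e)=\lambda$. At the point of the blocked geodesic which lies over the center of $B$, we have $\delta\geq\epsilon$. So $B$ lifts to $\G$, which gives a map
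$$
s\colon B\times A\to\X,\qquad\pi\big(s(g,y)\big)=gy.
$$
It is Lipschitz, and so extends continuously to $\overline B\times A$, with values in the completion of a component of $\X$. If $s(e,\cdot)$ took values in $\X$, it would be a lift of $e$, and $\lambda$ would not be blocked. Hence $s(e,p)\notin\X$ for some $p\in A$.

Suppose that $\langle\eta+\tau_w,\lambda\rangle<0$ for some $\eta\in\fk_p$ and $w\in T_pA$. Then $g_t:=\exp(t\eta)\exp(t\tau_w)$ lies in $B$ for small $t>0$, and $y_t:=\exp_p(-tw)\in A$ satisfies $g_ty_t=p$. So $s(g_t,y_t)$ is constant, and $s(e,p)\in\X$, a contradiction. Therefore $\lambda=\tau_v$ with $v\perp T_pA$.

For $y\in A$, let $\kappa(y)$ be the $\fk_y$-component of $\lambda$. Transvecting from $p$ shows that
$$
|\kappa(\exp_pw)|=\big|[\tau_w,\tau_v]\big|+O(|w|^2),\qquad w\in T_pA.
$$
Write each $x\in X$ near $p$ as $\exp_y\nu$, where $y=y(x)\in A$ and $\nu\perp T_yA$. For a small constant $a>0$, set
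$$
g(x):=\exp(\tau_\nu)\exp\big(-a\kappa(y)\big),\qquad f(x):=b\big(g(x)\big).
$$
Then $g(x)y(x)=x$, $g(p)=e$, $f(p)=0$, and $df_p(v)=1$. Since $\langle\lambda,\kappa\rangle=|\kappa|^2$, on $A$ we have
$$
f=-a|\kappa|^2+O(a^2|\kappa|^2)\leq-\frac a2|\kappa|^2.
$$
As $A$ is totally geodesic, it follows that $df_p(w)=0$ and $\Hess f(w,w)\leq-a|[\tau_w,\tau_v]|^2$ for all $w\in T_pA$.

On $\{f<0\}$ the map $x\mapsto s(g(x),y(x))$ is a continuous section of $\pi$. So it consists of the germs of a local isometry. Suppose that some extremal plane in $T_pA$ has no nonzero vector which commutes with $v$. Then Corollary \ref{cor:hartogs} extends this local isometry across $p$. Its germ at $p$ is $s(e,p)$, which is again a contradiction.
\end{proof}

In rank one no vector $v$ as in Lemma \ref{lem:blocked} exists, and completeness of $\G$ follows at once. In higher rank we conclude by an argument modeled on Bony's propagation of maxima \cite{Bo}.

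\begin{proof}[Proof of Theorem \ref{thm:main2}]
Suppose, as above, that $\G$ is incomplete. Let $\ft\subset\fg$ be the Lie algebra generated by the fields $\tau_w$, $w\in T_pA$. It does not depend on $p\in A$. We claim that all blocked vectors lie in finitely many disjoint compact sets, each contained in a subalgebra $\fn\subset\fg$ with $\fn^\perp\cap\fp_p\neq0$ for $p\in A$.

If $k>0$, then by Lemmas \ref{lem:blocked} and \ref{lem:algebra}(ii) every blocked vector lies in the unit sphere of the centralizer $\fn$ of $\ft$. Since $\ft\cong\mathfrak{so}(3)$, we have $\ft=[\ft,\ft]\subset\fn^\perp$. This gives the claim.

If $k=0$, then $\ft$ is abelian and is identified with $\fa=T_pA$. Let $\lambda=\tau_v$ be as in Lemma \ref{lem:blocked}. By \eqref{eq:roots}, the vectors of $\fa$ which commute with $v$ form the intersection of the hyperplanes $\ker\alpha$, taken over the roots for which $v$ has a nonzero $\fp_\alpha$-component. If this intersection had codimension at least $2$, then a generic plane in $\fa$ would be extremal and would meet it trivially. So it is a single root hyperplane $H\subset\ft$, and $\lambda$ lies in the centralizer $\fn_H$ of $H$. There are finitely many root hyperplanes in $\ft$, and they do not depend on $p$.

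Furthermore, $\lambda$ is orthogonal to the centralizer $\ft\oplus\fm$ of $\ft$, and this centralizer equals $\fn_H\cap\fn_{H'}$ whenever $H\neq H'$. So the unit spheres of the spaces $\fn_H\cap(\ft\oplus\fm)^\perp$ are disjoint. Since $\dim\fa\geq2$, some root $\beta$ does not vanish on $H$, and $\tau_w\in[H,\fg]\subset\fn_H^\perp$ for $w\in\fp_\beta$. This proves the claim.

For each such $\fn$ we have $[\fn,\fn^\perp]\subset\fn^\perp$, so the subalgebra generated by $\fn^\perp$ is an ideal of $\fg$. It meets $\fp_p$ in a nonzero invariant subspace. By irreducibility it contains $\fp_p$, and so it equals $\fg$.

At any point $z$ where $\delta$ is differentiable, the only blocked vector is $-\nabla\delta(z)$, because $\delta$ is $1$-Lipschitz and decreases at unit rate along blocked geodesics. By Rademacher's theorem this applies almost everywhere. Fix one such point $z_0$. The blocked vectors at nearby points are close to $-\nabla\delta(z_0)$, so by the claim they all lie in the same $\fn$. Thus the derivatives of $\delta$ along the left-invariant fields in $\fn^\perp$ vanish almost everywhere near $z_0$. Being Lipschitz, $\delta$ is constant along the flow lines of these fields there. Since $\fn^\perp$ generates $\fg$, the Chow-Rashevskii theorem shows that $\delta$ is constant near $z_0$. This contradicts $|\nabla\delta(z_0)|=1$.

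Hence $\G$ is complete, and so it covers $G$. Any path in $X$ which starts at $p\in A$ has the form $g_tp$, with $g_0=e$. Lifting $g_t$ to $\G$ continues $F$ along this path. Since $X$ is simply connected, $F$ extends to a local isometry $X\to M$, which is a covering because $X$ is complete.
\end{proof}

\begin{note}\label{note:reducible}
Theorem \ref{thm:main} can fail for reducible $X$ when $k\neq0$. Let $g_1$, $g_2$ be the round metrics on $\mathbf S^2$ with curvatures $1$ and $1/4$. Consider $g_1+e^{2\epsilon h}g_2$ on $\mathbf S^2\times\mathbf S^2$, where $h$ is supported in a small ball. The spheres $\mathbf S^2\times\{y\}$ stay totally geodesic, so their tangent planes are critical points of $K$, with value $1$. For $\epsilon=0$ such a plane is the unique maximum of $K$ at its base point, and is nondegenerate. Thus $K\leq1$ for small $\epsilon$, while for suitable $h$ the scalar curvature is not constant. Theorem \ref{thm:main2} fails on $\mathbf S^2\times\mathbf S^2$ for $k=0$ as well, since one factor may be perturbed away from its equator.
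\end{note}

\begin{note}\label{note:ball}
Let $X$ be compact of rank one with $k=\max K_X=4$, and let $r$ be the distance from a point. Then $s:=-\cos2r$ is smooth, and $\Hess s\geq-4sI$. Given $r_0<\pi/4$, choose a smooth convex function $\chi$ which vanishes for $s\leq-\cos2r_0$, and is affine and positive for $s\geq0$. Then $s\chi'(s)\leq\chi(s)$. Multiplying the metric by $e^{2h}$, where $h:=\chi(s)$, gives sectional curvatures at most
$$
e^{-2h}\big(4-\operatorname{tr}_\sigma\Hess h\big)\leq e^{-2h}(4+8h)\leq4.
$$
The last inequality is strict wherever $h>0$, so the new metric is not symmetric. Hence the neighborhood of $A$ in Theorem \ref{thm:main2} cannot be replaced by a ball of radius less than $\pi/4$. In the quaternionic projective spaces and the Cayley plane this radius is sharp, since every ball of radius greater than $\pi/4$ contains a totally geodesic $2$-sphere of curvature $4$.
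\end{note}

\end{document}
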